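\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Mov}{\overline{\mathrm{Mov}}}
\newcommand{\Eff}{\overline{\mathrm{Eff}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
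\newcommand{\bQ}{\mathbb{Q}}

\begin{document}

\title[Movable cones of Calabi--Yau varieties]
{Movable cones of Calabi--Yau varieties in families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J32, 14E30; Secondary 14D07, 14E05}
\keywords{Calabi--Yau varieties, movable cone, deformation, flop}

\begin{abstract}
We prove that, in a projective family of Calabi--Yau varieties of any dimension with
$\bQ$-factorial terminal singularities, the movable cone, the pseudo-effective cone and
the action of the birational automorphism group on them are locally constant over a dense
Zariski open subset of the base. The cone conjecture is not assumed.
For the proof, we show that the pairs of birational fibers in two such families form a
Zariski closed set.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

All schemes in this paper are separated and of finite type over $\mathbb{C}$, and a point is a closed
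point unless we say otherwise.

\begin{defn}
A normal projective variety $X$ of dimension $n \ge 3$ is called a {\it Calabi--Yau variety} if it has
$\bQ$-factorial terminal singularities, $K_X \sim 0$ and
$H^1(X,\cO_X)=H^2(X,\cO_X)=0$.
A {\it family of Calabi--Yau varieties} is a flat projective morphism $f\colon \cX \to S$
whose fibers $X_s$ are all Calabi--Yau varieties.
\end{defn}

The birational geometry of such an $X$ is described by the closed movable cone $\Mov(X)$ and the
pseudo-effective cone $\Eff(X)$ in the real N\'eron--Severi space $N^1(X)$, together with the image
$\Gamma(X)$ of $\Bir(X)$ in $\GL(N^1(X))$.
In a family, the cones are constant outside a countable union of proper closed subsets of the base.
They may have infinitely many faces, and each face may jump along its own locus.
Thus the problem is whether these loci can be Zariski dense.

Our main result says that they cannot.

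\begin{thm}\label{thm:cones}
Let $f \colon \cX \to S$ be a family of Calabi--Yau varieties over a variety $S$.
Then there are an \'etale morphism $U \to S$ from a variety $U$ and line bundles $L_1,\ldots,L_\rho$ on
$\cX \times_S U$ which give a basis of $N^1(X_s)$ for every $s \in U$, such that the
following are independent of $s \in U$ in this basis.
\begin{enumerate}
\item[(i)] The cone $\Mov(X_s)$.
\item[(ii)] The cone $\Eff(X_s)$ and the volume function on $N^1(X_s)$.
\item[(iii)] The group $\Gamma(X_s)$.
\end{enumerate}
\end{thm}

By Noetherian induction, only finitely many such cones and groups occur in a bounded family, up to
rational linear isomorphism.

Wilson (\cite{Wil92}) proved that the K\"ahler cone of a smooth Calabi--Yau $3$-fold jumps only in the
presence of certain surfaces fibered in conics over an elliptic curve. These surfaces also show that
we have to shrink $S$.
Lutz (\cite{Lut24}, \cite{Lut26}) compared the cones of a $3$-fold with those of its general deformation
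by means of reflection groups.
For $\bQ$-factorial terminal Fano varieties, the movable and effective cones are constant by
de Fernex and Hacon (\cite{dFH11}).
Choi, Li, Li and Zhou (\cite{CLLZ}) obtained generic constancy of cones for a class of varieties which
axiomatizes the Morrison--Kawamata cone conjecture (cf.\ \cite{Kaw97}).
Theorem \ref{thm:cones} needs no such assumption and holds in every dimension.

We deduce Theorem \ref{thm:cones} from the following finiteness result.

\begin{thm}\label{thm:relation}
Let $\cX \to S$ and $\cY \to T$ be families of Calabi--Yau varieties.
\begin{enumerate}
\item[(i)] The set $\{(s,t) \mid X_s \text{ is birational to } Y_t\}$ is Zariski closed in $S \times T$.
\item[(ii)] There is an integer $N$ such that each birational class contains at most $N$ isomorphism
classes of fibers of $\cY \to T$.
\end{enumerate}
\end{thm}

It is standard that the set in (i) is a countable union of closed subsets (cf.\ \cite{MM64}); the point is
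that finitely many suffice.
Szendr\H{o}i (\cite{Sze99}) used the period map to prove finiteness results of this type for a fixed smooth
Calabi--Yau $3$-fold. See \cite{Ser26} for related results on the models of a fixed variety in any
dimension. For Theorem \ref{thm:cones}, it is essential that both varieties move.

\begin{rem}
We do not prove the analogue of Theorem \ref{thm:cones} for the nef cone.
Our argument detects a contracted divisor which fails to deform, but it does not detect a small
contraction which fails to deform.

Theorem \ref{thm:cones} is false for K3 surfaces, since the Picard number can jump on a dense set.
It is also false for the blow-ups of $\mathbb{P}^2$ at $9$ points, which have $h^1(\cO)=h^2(\cO)=0$, since
$(-2)$-curves appear along infinitely many divisors of the parameter space.
\end{rem}

\subsection{Comments on the proofs}

Suppose that the movable cone jumps at the fiber $X_0$ of a family $\cX$ over a curve.
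Then some flop of the total space modifies a divisor of the central fiber.
By further flops, we obtain a second family $\cX'$ with the same central fiber $X_0$ which is birational
to $\cX$, but is a different deformation of $X_0$.
For smooth $3$-folds, such pairs of families appear in \cite{Wil92} and \cite{Sze00}.
The two families give a branch of the birational equivalence relation which meets the diagonal at
$X_0$. By Theorem \ref{thm:relation}, this can happen only over a proper closed subset of $S$.

For Theorem \ref{thm:relation}, we first show that a birational map deforms along with its source
(Proposition \ref{prop:deformmap}).
This is known for $3$-folds (\cite[\S 12]{KM92}) and has an analogue for symplectic manifolds
(\cite{Huy97}). We prove it by running the minimal model program in a family as in \cite{dFH11}.
It implies that each branch of the relation dominates a whole component of the Hilbert scheme.
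Hence we can count the branches at a very general point, where we use periods as in \cite{Sze99}.

\section{Flops of a family of Calabi--Yau varieties}

In this section, $C$ is a smooth irreducible curve, and a family means a family of Calabi--Yau
varieties of dimension $n$. A birational map is {\it small} if it is an isomorphism in codimension $1$.

\subsection{Preliminaries on families over a curve}

We collect the standard results which we need.

\begin{fact}\label{fact:standard}
\begin{enumerate}
\item[(i)] For a flat projective morphism, the set of points whose fibers are Calabi--Yau varieties is open.
(See \cite[Chapter VI, \S 5]{Nak04} for terminal singularities and \cite[Theorem 12.1.10]{KM92} for
$\bQ$-factoriality.)
\item[(ii)] A line bundle on a fiber of a family extends over an \'etale neighborhood of the point, since
$H^2(X_s,\cO_{X_s})=0$ (\cite{Kle05}).
\item[(iii)] Let $\cX \to C$ be a family. Then $\cX$ is $\bQ$-factorial and terminal, $K_{\cX}$ is a
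pull-back from $C$, and $(\cX,X_c)$ is plt for all $c \in C$
(\cite[\S 12.1]{KM92}, \cite[\S 3]{dFH11}, \cite[Theorem 5.50]{KM98}).
\item[(iv)] A birational map between terminal varieties which are projective over a base and have relatively
nef canonical divisors is small (\cite[\S 3.8]{KM98}).
\item[(v)] Let $f\colon\cX \to C$ be a family and $D$ an $f$-big $\bQ$-divisor. Then there is a $D$-MMP over
$C$ which ends with a model on which $D$ is relatively semiample (\cite{BCHM}).
Indeed, a small positive multiple of $D$ is relatively $\bQ$-linearly equivalent to $K_{\cX}+\Delta$ for a
klt pair $(\cX,\Delta)$ with $f$-big $\Delta$.
\end{enumerate}
\end{fact}

The small steps of the MMP in (v) are called {\it flops}. Each of them is given by small projective
morphisms $\cX^i \to \cZ \leftarrow \cX^{i+1}$ to a normal variety $\cZ$ which is projective over $C$.

\begin{rem}\label{rem:specialize}
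Let $\Phi \colon \cX \dashrightarrow \cX'$ be a birational map of families over $C$.
It is small by (iii) and (iv). Hence it induces a birational map $X_c \dashrightarrow X'_c$ for
every $c \in C$. Moreover, $\Phi$ is an isomorphism if it identifies two relatively ample line
bundles over a dense open subset of $C$, because every vertical divisor is a pull-back from $C$.
\end{rem}

A $\bQ$-Cartier divisor $D$ on a projective variety with an ample divisor $A$ is numerically trivial if and
only if $D\cdot A^{n-1}=D^2 \cdot A^{n-2}=0$. Therefore we have the following principle.
\begin{equation}\label{eq:numtriv}
\parbox{0.86\textwidth}{For a flat projective morphism with integral fibers over a variety, a line bundle
which is numerically trivial on one geometric fiber is so on all of them.}
\end{equation}
If the fibers satisfy $h^1(\cO)=0$, then such a line bundle is torsion on the generic fiber.

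\begin{lem}\label{lem:picard}
The Picard number of the fibers is constant in a family over a variety.
\end{lem}

\begin{proof}
We may assume that the base is $C$. Let $\rho$ be the Picard number of the geometric generic fiber.
We have $\rho(X_c) \le \rho$ by Fact \ref{fact:standard}(ii) and (\ref{eq:numtriv}).
After a finite base change, there are $\rho$ independent divisors on the generic fiber. Their closures are
$\bQ$-Cartier by Fact \ref{fact:standard}(iii), and so $\rho(X_c) \ge \rho$ by (\ref{eq:numtriv}).
\end{proof}

We say that a family $\cX \to C$ is {\it split} if $\Pic(\cX)$ spans $N^1(X_c)$ for one, and hence for
every, $c \in C$. Any family becomes split over an \'etale neighborhood of a given point.

\begin{lem}\label{lem:small}
Let $\cX \to C$ be a split family. Let $\cX^+$ be a normal $\bQ$-factorial variety, projective over $C$,
with a small birational map $\cX \dashrightarrow \cX^+$ over $C$. Then $\cX^+ \to C$ is a split family.
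\end{lem}

\begin{proof}
Let $c \in C$. The divisors $K_{\cX}+X_c$ and $K_{\cX^+}+X^+_c$ are pull-backs of the same divisor on $C$.
Hence $(\cX^+,X_c^+)$ is plt. By adjunction, $X_c^+$ is normal and klt with $K_{X_c^+} \sim 0$, so it has
canonical singularities. It is birational to $X_c$, and both have rational singularities. Thus
$H^i(X_c^+,\cO_{X_c^+})=0$ for $i=1,2$.

Each divisorial valuation has the same discrepancy over $X_c$ and $X_c^+$. Since $X_c$ is terminal, each
prime divisor of $X^+_c$ is a divisor on $X_c$. Hence we have a surjection
\[
\pi \colon \Cl(X_c)_{\bQ} \longrightarrow \Cl(X^+_c)_{\bQ},
\]
whose source has dimension $\rho:=\rho(X_c)$.
Take $\rho$ divisors on $\cX$ which give a basis of $N^1(X_c)$. Their strict transforms on $\cX^+$ are
$\bQ$-Cartier. They are numerically independent on $X_c^+$ by (\ref{eq:numtriv}), since the generic
fibers of $\cX$ and $\cX^+$ have the same class group.
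It follows that $\pi$ is bijective and that $X^+_c$ is $\bQ$-factorial of Picard number $\rho$.
In particular, no divisor of $X_c$ is contracted, and $X^+_c$ is terminal.
\end{proof}

\begin{defn}
A birational map $\Phi \colon \cX \dashrightarrow \cX'$ of families over $C$ is {\it strict at}
$0 \in C$ if it restricts to an isomorphism of open subsets $V \subset \cX$ and $V' \subset \cX'$ such that
$X_0 \setminus V$ and $X'_0 \setminus V'$ have dimension at most $n-2$.
\end{defn}

Composites and inverses of such maps are strict at $0$. If $\Phi$ is strict at $0$, then the strict
transform of divisor classes commutes with the restriction to the fiber over $0$.
Any $\Phi$ is strict at all but finitely many points.
Note that $X_0 \dashrightarrow X_0'$ is small even when $\Phi$ is not strict at $0$.

\subsection{Deformations of a birational map}

For a divisor $D$ on $\cX$, we write $D_c$ for its restriction to $X_c$ and $\vol_\eta(D)$ for its volume on
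the geometric generic fiber. The volume is a continuous function of the numerical class
(\cite[\S 2.2]{Laz04}).

\begin{lem}\label{lem:mmp}
Let $f \colon \cX \to C$ be a split family and $0 \in C$. Let $D$ be a $\bQ$-divisor on $\cX$ such that $D_0$ is
big and belongs to $\Mov(X_0)$. Then $D$ is $f$-big, and each step of a $D$-MMP over $C$ is a flop
which is strict at $0$.
\end{lem}

\begin{proof}
We first assume that $D$ is $f$-big. Let $g\colon \cX \to \cZ$ be a $D$-negative extremal contraction.
The set $\Exc(g) \cap X_0$ is covered by contracted curves, and they are proportional in $N_1(X_0)$ since
$f$ is split. Suppose that this set contains a divisor of $X_0$. Then a linear system on $X_0$ without fixed
components has non-negative degree on one, and hence on all, of these curves.
The same holds for $D_0 \in \Mov(X_0)$, which is a contradiction. Thus
\[
\dim (\Exc(g) \cap X_0) \le n-2.
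\]
An exceptional divisor of $g$ cannot be a fiber of $f$, so it would meet $X_0$ in a divisor. Hence $g$ is
small. By Lemma \ref{lem:small}, its flop $\cX^+$ is a split family. The flop is an isomorphism on
$\cX \setminus \Exc(g)$, and $X_0 \dashrightarrow X^+_0$ is small. Hence the flop is strict at $0$, and the
transform of $D$ satisfies our assumption on $X_0^+$. We can now repeat the argument.

Next we show that $D$ is $f$-big. Let $A$ be $f$-ample and
\[
\lambda_0 := \inf \{ \lambda \ge 0 \mid D+\lambda A \text{ is $f$-big} \}.
\]
Take a rational number $\lambda>\lambda_0$. By the first part, $D+\lambda A$ becomes relatively nef after
flops which are strict at $0$. On this model, its volume on each geometric fiber is the top
self-intersection number, which is constant. Therefore
\[
\vol_\eta(D+\lambda A) = \vol(D_0+\lambda A_0) \ge \vol(D_0)>0.
\]
By continuity, $D+\lambda_0 A$ is $f$-big. Since bigness is an open condition, we obtain $\lambda_0=0$.
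\end{proof}

\begin{prop}\label{prop:deformmap}
Let $\cX \to C$ be a split family and $\varphi \colon X_0 \dashrightarrow X'$ a birational map to a
Calabi--Yau variety. Then there are a split family $\cX' \to C$ with $X'_0=X'$ and a birational map
$\cX \dashrightarrow \cX'$ over $C$ which is strict at $0$ and induces $\varphi$.
\end{prop}

\begin{proof}
The map $\varphi$ is small. Take an ample divisor $A'$ on $X'$ and a $\bQ$-divisor $D$ on $\cX$ such that
$D_0 \sim_{\bQ} \varphi^{-1}_*A'$. By Lemmas \ref{lem:mmp} and \ref{lem:small}, a $D$-MMP is strict at $0$ and
ends with a split family $\cX'$ on which the transform $D'$ of $D$ is relatively semiample.
Sufficiently divisible multiples of $D'_0$ and $A'$ have the same section ring. Hence the induced map
$X'_0 \dashrightarrow X'$ is a small projective morphism. It is an isomorphism since $X'$ is $\bQ$-factorial.
\end{proof}

\section{Birational equivalence in families}

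\subsection{Preliminaries on Hilbert schemes and periods}\label{subsec:hilb}

Fix a projective space $\mathbb{P}^r$ and a Hilbert polynomial. Let $H$ be the subset of the Hilbert scheme
consisting of the Calabi--Yau varieties $X \subset \mathbb{P}^r$ such that
$H^0(\mathbb{P}^r,\cO(1)) \to H^0(X,\cO_X(1))$ is bijective. The higher cohomology of $\cO_X(1)$ is zero by the
Kodaira vanishing theorem. Thus $H$ is open by Fact \ref{fact:standard}(i), and we give it the reduced
structure. The group $G:=\PGL(r+1)$ acts on $H$, and its orbits are the isomorphism classes of the pairs
$(X,\cO_X(1))$.

\begin{rem}\label{rem:embed}
Let $\cX \to C$ be a family whose fiber $X_0$ is identified with $X_h$ for some $h \in H$.
Over an \'etale neighborhood of $0$, we can extend $\cO_{X_h}(1)$ and then its sections.
This gives a morphism from that neighborhood to $H$ which induces the family and sends $0$ to $h$.
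\end{rem}

\begin{lem}\label{lem:orbits}
\begin{enumerate}
\item[(i)] A non-ruled variety which spans $\mathbb{P}^r$ has a finite stabilizer in $G$. In particular, all
orbits in $H$ are closed and have dimension $\dim G$.
\item[(ii)] Each birational class is a countable union of orbits.
\end{enumerate}
\end{lem}

\begin{proof}
(i) An infinite stabilizer contains $\mathbb{G}_a$ or $\mathbb{G}_m$, and then the variety is ruled. Hence all
orbits in $H$ have the same dimension, and none of them lies in the boundary of another.

\noindent(ii) Let $\varphi \colon X \dashrightarrow X_h$ be a birational map of Calabi--Yau varieties.
Since it is small, the pair $(X_h,\cO(1))$ is determined by the section ring of the class
$\varphi^{-1}_*\cO(1) \in \Cl(X)$. The group $\Cl(X)$ is finitely generated since a resolution of $X$ has
irregularity $0$.
\end{proof}

We use the following two theorems.

\begin{fact}\label{fact:hodge}
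\begin{enumerate}
\item[(i)] (\cite[Theorem 1.1]{CDK95}) Let $\mathbb{V}$ be a polarized variation of integral Hodge structure of
weight $0$ on a smooth variety $B$. Then the pairs $(b,u)$, where $u \in \mathbb{V}_b$ is an integral Hodge
class of norm at most a given constant, form an algebraic scheme which is finite over $B$.
\item[(ii)] (\cite[Theorem 1.1]{Kaw85}) Let $g \colon Y \to B$ be a fiber space of smooth projective varieties
whose geometric generic fiber has a good minimal model. Then
$\kappa(B,\det g_*\omega_{Y/B}^{\otimes m}) \ge \Var(g)$ for some $m>0$.
\end{enumerate}
\end{fact}

Let $\tilde X$ be a projective resolution of a Calabi--Yau variety $X$. Let $T(X)$ be the smallest saturated
Hodge substructure of $H^n(\tilde X,\mathbb{Z})/(\text{torsion})$ whose complexification contains
$H^{n,0}$. It lies in the primitive cohomology for any ample class, so the cup product polarizes it up to
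a fixed sign. The pull-back by a birational morphism of smooth projective varieties is an isometry onto a
direct summand. Hence the polarized Hodge structure $T(X)$ is a birational invariant of $X$.

\begin{prop}\label{prop:verygeneral}
Let $H_1$ be an irreducible component of $H$. Then there is a countable union $\Sigma$ of proper closed
subsets of $H_1$ such that each birational class meets $H_1 \setminus \Sigma$ in only finitely many orbits.
\end{prop}

\begin{proof}
Over a smooth dense open subset $H^\circ \subset H_1$, the universal family has a simultaneous projective
resolution. Its cohomology in degree $n$ is a variation of Hodge structure. Let $\Sigma$ be the union of
$H_1 \setminus H^\circ$ and the locus where the Mumford--Tate group is not the generic one. This is a
countable union of proper closed subsets by \cite[Proposition 7.5]{Del72} and Fact \ref{fact:hodge}(i).

For $h \notin \Sigma$, the parallel transport of $T(X_h)$ is a Hodge substructure everywhere, and it contains
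$H^{n,0}$. By minimality, it is equal to $T(X_{h'})$ at every $h' \notin \Sigma$. Thus we obtain a polarized
subvariation $\mathbb{T}$ on $H^\circ$ with $\mathbb{T}_h=T(X_h)$ for $h \notin \Sigma$.

Fix a Calabi--Yau variety $X$, and let $Z$ be the set of pairs $(h,u)$ of $h \in H^\circ$ and a Hodge isometry
$u\colon T(X) \to \mathbb{T}_h$. Such $u$ is an integral Hodge class of $\Hom(T(X),\mathbb{T})$ of a fixed norm,
and being an isometry is preserved by parallel transport. Hence $Z$ is algebraic and finite over $H^\circ$ by
Fact \ref{fact:hodge}(i). Its image contains every $h \notin \Sigma$ such that $X_h$ is birational to $X$.
Since $Z$ has finitely many irreducible components, it is enough to prove the following.

\begin{claim}
Let $C$ be a smooth irreducible curve with a morphism to $Z$. Then its image in $H$ lies in one orbit.
\end{claim}

\begin{proof}[Proof of Claim]
The pull-back of $\mathbb{T}$ to $C$ is constant. Let $g \colon Y \to B$ be a semistable reduction of the
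resolved family over a smooth projective curve $B$. The line bundle $g_*\omega_{Y/B}$ is the canonical
extension of the Hodge bundle $H^{n,0}$ (cf.\ \cite{Kaw82}). It is trivial, because $H^{n,0}$ lies in the constant
direct summand $\mathbb{T}_{\bQ}$.
Hence $K_{Y/B} \sim E$ for an effective divisor $E$ with $g_*\cO_Y(E)=\cO_B$.
As the fibers of $g$ are reduced, each of them has a component which is not contained in $E$. All
plurigenera of a general fiber are $1$, and so $g_*\cO_Y(mE)=\cO_B$ for all $m>0$.

By Fact \ref{fact:hodge}(ii), we have $\Var(g)=0$, that is, the general fibers are birational to each other. By
Lemma \ref{lem:orbits}, a dense open subset of $C$ maps into a countable union of closed orbits. One of these
orbits must contain the image of $C$.
\end{proof}

This proves Proposition \ref{prop:verygeneral}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:relation}}

\begin{thm}\label{thm:hilb}
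Let $(H,G)$ and $(H',G')$ be as in Section \ref{subsec:hilb}, and let
\[
R := \{(h,h') \in H \times H' \mid X_h \text{ is birational to } X_{h'}\}.
\]
Then $R$ is closed, and each fiber $R_h \subset H'$ is a finite union of $G'$-orbits.
\end{thm}

\begin{proof}
The graphs of birational maps $X_h \dashrightarrow X_{h'}$ are parametrized by countably many varieties over
$H \times H'$. By Remark \ref{rem:specialize} applied to curves, the closures of their images are contained in
$R$. Thus $R$ is a countable union of irreducible closed subsets. Since $\mathbb{C}$ is uncountable, every
irreducible constructible subset of $R$ lies in one of them. We call the maximal ones the {\it branches} of $R$.

Each branch $W$ is invariant under the connected group $G \times G'$. By Lemma \ref{lem:orbits}, the closed set
$W_h$ is a countable, and hence a finite, union of orbits. In particular, it is empty or has pure dimension
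$\dim G'$. It remains to show that there are finitely many branches.

\begin{claim}\label{claim:dominate}
The images of a branch $W$ in $H$ and in $H'$ are dense in irreducible components.
\end{claim}

\begin{proof}[Proof of Claim]
By symmetry, we consider only $H$. Take a point $(h,h') \in W$ which lies on no other branch. Suppose that the
closure $V$ of the image of $W$ is not a component of $H$. Then there is a morphism $u\colon(C,0) \to (H,h)$
from a smooth irreducible curve whose image is not contained in $V$. We may assume that the induced family is
split. By Proposition \ref{prop:deformmap}, it is birational over $C$ to a family with central fiber $X_{h'}$.
After an \'etale base change, Remark \ref{rem:embed} gives a morphism $u' \colon (C,0) \to (H',h')$ inducing
the latter family. The image of $(u,u')$ lies in $R$ by Remark \ref{rem:specialize}. Hence it lies in a branch
through $(h,h')$, which has to be $W$. This contradicts the choice of $u$.
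\end{proof}

Suppose that there are infinitely many branches. By Claim \ref{claim:dominate}, we have distinct branches
$W^1,W^2,\ldots$ which dominate the same components $H_1 \subset H$ and $H'_1 \subset H'$.
Let $\Sigma \subset H'_1$ be as in Proposition \ref{prop:verygeneral}. For each $i$, the set
\[
F^i := W^i \cap \Big( (H_1 \times \Sigma) \cup \bigcup_{j \neq i} W^j \Big)
\]
is a countable union of proper closed subsets of $W^i$. Over a very general $h \in H_1$, these subsets have
fibers of dimension less than $\dim G'$, while every $W^i_h$ is non-empty. Hence we can choose
$h_i' \in W^i_h \setminus F^i_h$ for all $i$.
The points $h'_i$ lie outside $\Sigma$ and in distinct orbits, and all $X_{h'_i}$ are birational to $X_h$.
This contradicts Proposition \ref{prop:verygeneral}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relation}]
We may assume that $S$ and $T$ are reduced. They are covered by finitely many open subsets over which the
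families are induced by morphisms to schemes $H$ and $H'$ as above. Thus (i) follows from Theorem
\ref{thm:hilb}. For (ii), we take $H=H'$. The orbits in $R_h$ are its irreducible components, and their number is
bounded since $R \to H$ is of finite type.
\end{proof}

\section{Constancy of the cones}

\subsection{Uniqueness of a birational family}

For a family $\cX \to C$ over a smooth curve and $0 \in C$, we consider the following condition.

\begin{enumerate}
\item[$(*)$] Let $\cX'$ be a family over an \'etale neighborhood of $0$ which is birational to the pull-back of
$\cX$ over this neighborhood. Then every isomorphism $X'_0 \to X_0$ extends to an isomorphism of the two
families over a smaller \'etale neighborhood of $0$.
\end{enumerate}

\begin{prop}\label{prop:unique}
Let $\cX \to S$ be a family of Calabi--Yau varieties over a variety. Then there is a dense open subset
$U \subset S$ such that, for each morphism $C \to U$ from a smooth irreducible curve, the induced family
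satisfies $(*)$ at every point of $C$.
\end{prop}

\begin{proof}
We may assume that the family is induced by a morphism $u \colon S \to H$. Let $R \subset H \times H$ be as in
Theorem \ref{thm:hilb}. Then
\[
Q := \{ (s,h) \in S \times H \mid (u(s),h) \in R, \ h \notin G \cdot u(s) \}
\]
is constructible. Each fiber $Q_s$ is a finite union of orbits, and so it is closed.
Over a dense open subset $U$, the fiber $Q_s$ is dense in the fiber of the closure of $Q$
(\cite[Proposition 9.5.3]{EGA}). Hence $Q$ is closed over $U$.
The stabilizer group scheme $\mathcal{G} \subset S \times G$ of $u$ is quasi-finite over $S$. By shrinking $U$, we
may assume that it is finite and \'etale over $U$.

Now take $C \to U$ and $0 \in C$. We keep the notation $\cX$, $u$ and $\mathcal{G}$ for the pull-backs, and we
replace $C$ by \'etale neighborhoods of $0$ freely. Let $\cX'$ be as in $(*)$ and identify $X'_0$ with $X_0$ by the
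given isomorphism. By Remark \ref{rem:embed}, $\cX'$ is induced by a morphism $u' \colon C \to H$ with
$u'(0)=u(0)$. We have $(u(c),u'(c)) \in R$ for all $c$. The curve $c \mapsto (c,u'(c))$ avoids the closed set $Q$ at
$c=0$, so we may assume that $u'(c) \in G \cdot u(c)$ for all $c$. Thus the transporter scheme
\[
P := \{ (c,\gamma) \in C \times G \mid \gamma \cdot u'(c)=u(c) \}
\]
surjects onto $C$. It has a rational section over a finite cover $C' \to C$ by a smooth curve.
By Remark \ref{rem:specialize}, this extends to an isomorphism of polarized families over $C'$, that is, to a
section of $P \times_C C'$. Hence $P \times_C C' \simeq \mathcal{G} \times_C C'$, and $P$ is \'etale over $C$ by
flat descent. An \'etale local section of $P$ through $(0,1)$ gives the required isomorphism.
\end{proof}

The following proposition relates $(*)$ to the cones.

\begin{prop}\label{prop:strict}
Let $\cX \to C$ be a split family which satisfies $(*)$ at $0$. Then every birational map over $C$ from $\cX$ to
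a family is strict at $0$.
\end{prop}

\begin{proof}
Let $\cX \dashrightarrow \cX^+$ be such a map, and let $D$ be the strict transform on $\cX$ of a relatively ample
divisor on $\cX^+$. Then $D_c$ is big and movable for a general $c$. By Lemma \ref{lem:mmp}, a $D$-MMP is a
sequence of flops
\[
\cX=\cX^0 \dashrightarrow \cX^1 \dashrightarrow \cdots \dashrightarrow \cX^m.
\]
The induced map $\cX^m \dashrightarrow \cX^+$ is a small projective morphism to a $\bQ$-factorial variety, and
so it is an isomorphism. It is enough to show that all these flops are strict at $0$.

Suppose not, and let $\cX^i \to \cZ \leftarrow \cX^{i+1}$ be the first flop which is not strict at $0$.
We apply Proposition \ref{prop:deformmap} to $\cX^{i+1}$ and the induced birational map
$X_0^{i+1} \dashrightarrow X_0$. Then we obtain a family $\cX'$ with $X'_0=X_0$ and a composite
\[
\Phi \colon \cX \dashrightarrow \cX^i \dashrightarrow \cX^{i+1} \dashrightarrow \cX'.
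\]
The first and the last maps are strict at $0$, and $\Phi$ induces the identity of $X_0$.
By $(*)$, after an \'etale base change, there is an isomorphism $\alpha \colon \cX' \to \cX$ which is the
identity on $X_0$. Let $\Psi := \alpha \circ \Phi$.

\begin{claim}\label{claim:identity}
The birational map $\Psi \colon \cX \dashrightarrow \cX$ is the identity.
\end{claim}

\begin{proof}[Proof of Claim]
Let $M$ be a relatively ample divisor on $\cZ$, and let $L$ and $L'$ be its strict transforms on $\cX$ and
$\cX'$. By strictness, $L_0$ is the transform of the pull-back of $M$ to $X_0^i$, and $L'_0$ is the transform of
the pull-back of $M$ to $X^{i+1}_0$. The varieties $X_0$, $X_0^i$ and $X_0^{i+1}$ are isomorphic in codimension
$1$, compatibly with their maps to $\cZ$. Hence $L_0 \sim_{\bQ} L'_0$.
By (\ref{eq:numtriv}), we have $\alpha^*L \sim_{\bQ} L'$ after shrinking $C$, and so
$\Psi^*L \sim_{\bQ} L$.

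The variety $\cZ$ is the relative $\Proj$ of the section ring of $L$. Thus $\Psi$ induces an automorphism $\psi$ of
$\cZ$ over $C$. It is linear for the embedding $\cZ \subset \mathbb{P}^l \times C$ by a sufficiently large and
divisible multiple of $M$, and we may assume that $Z_0$ spans $\mathbb{P}^l$.
The fiber $Z_0$ is an irreducible and generically reduced Cartier divisor on a normal variety, so it is integral.
It is birational to $X_0$, and $\psi$ is the identity on it. By Lemma \ref{lem:orbits}(i), the stabilizer group scheme
of $\cZ$ in $\PGL(l+1) \times C$ has a finite, and hence reduced, fiber over $0$. Therefore it is unramified along
this fiber. Its two sections $\psi$ and $1$ agree at $0$, so they are equal.
\end{proof}

By Claim \ref{claim:identity}, $\Phi=\alpha^{-1}$ is an isomorphism. Then $\cX^i \dashrightarrow \cX^{i+1}$ is a
composite of maps which are strict at $0$. Strictness can be checked after an \'etale base change, so this
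contradicts the choice of $i$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cones}}

By Fact \ref{fact:standard}(ii), (\ref{eq:numtriv}) and Lemma \ref{lem:picard}, there is an irreducible \'etale
neighborhood $U$ of a smooth point of $S$ with line bundles $L_1,\ldots,L_\rho$ which give a basis of
$N^1(X_s)$ for all $s \in U$. We shrink $U$ as in Proposition \ref{prop:unique}.

Any two points of $U$ are the images of points $a$ and $b$ of a smooth irreducible curve $C$ mapping to $U$.
Let $f \colon \cX \to C$ be the induced split family. By Propositions \ref{prop:unique} and \ref{prop:strict}, every
birational map over $C$ from $\cX$ to a family is strict at all points of $C$. The same holds over any finite cover of
$C$ by a smooth curve.

\vspace{2mm}

\noindent(i) Let $D$ be a rational combination of the $L_j$ such that $D_a$ lies in the interior of $\Mov(X_a)$.
By Lemma \ref{lem:mmp}, $D$ becomes relatively semiample after a sequence of flops. Their composite is strict
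at $b$, and so $D_b \in \Mov(X_b)$. This shows $\Mov(X_a) \subset \Mov(X_b)$, and we have equality by symmetry.

\vspace{2mm}

\noindent(ii) Let $D$ be an $f$-big $\bQ$-divisor and $\cX \dashrightarrow \cZ$ a $D$-MMP, so that the transform
$D_{\cZ}$ is relatively nef and big. The contracted divisors dominate $C$ and have discrepancy $0$ over $\cZ$.
By \cite[Corollary 1.4.3]{BCHM}, there is a projective birational morphism $g \colon \cY \to \cZ$ from a
$\bQ$-factorial variety which extracts exactly these divisors. Then $\cX \dashrightarrow \cY$ is small, and $\cY$ is a
family by Lemma \ref{lem:small}. The transform of $D$ on $\cY$ is
\[
D_{\cY} = g^*D_{\cZ}+F
\]
for an effective $g$-exceptional $\bQ$-divisor $F$.

Let $c \in C$. Each component of $g(F)$ dominates $C$ and has dimension at most $n-1$, so its fiber over $c$ has
dimension at most $n-2$. Hence $F_c$ is exceptional for the birational morphism $Y_c \to Z_c$. Since
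$\cX \dashrightarrow \cY$ is strict at $c$, we obtain
\[
\vol(D_c) = \vol\big((D_{\cY})_c\big) = \big(D_{\cZ}|_{Z_c}\big)^n = \vol_\eta(D).
\]
By continuity, the volume function of $X_c$ agrees with $\vol_\eta$ on the closure of the cone of $f$-big
classes. In particular, it vanishes on the boundary of this cone. The big cone of $X_c$ is connected, so it is
equal to the cone of $f$-big classes. Hence the volume function and $\Eff(X_c)$ do not depend on $c$.

\vspace{2mm}

\noindent(iii) Let $\varphi \in \Bir(X_a)$. By Proposition \ref{prop:deformmap}, it is induced by a birational map
$\cX \dashrightarrow \cX'$ with $X'_a=X_a$. By $(*)$, the identity of $X_a$ extends to an isomorphism
$\cX' \to \cX$ over an \'etale neighborhood of $a$. Let $C'$ be the normalization of $C$ in the function field of
this neighborhood. The composite is a birational self-map of $\cX \times_C C'$ which induces $\varphi$ at a point
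over $a$. It is strict at all points of $C'$, so it acts on $N^1$ of every fiber by the same matrix.
By restricting it to a fiber over $b$, we see that $\Gamma(X_a) \subset \Gamma(X_b)$.
Equality follows by symmetry, and the proof of Theorem \ref{thm:cones} is complete. \qed

\end{document}
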